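\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}

\title{Six is the optimal additive stretch for spanners with $O(n^{4/3})$ edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
La and Le (2024) showed that every weighted graph on $n$ vertices has a $+6W$ spanner with $\tilde{O}(n^{4/3})$ edges, where $W$ is the largest edge weight on the shortest path being approximated. Two questions remained. Ahmed, Bodwin, Sahneh, Kobourov, and Spence (WG 2020) had asked for $O(n^{4/3})$ edges, with no logarithmic loss. An older question, open even for unweighted graphs, is whether this size can be achieved with stretch $+4$.

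We answer both questions. We construct a $+6W$ spanner with $O(n^{4/3})$ edges in deterministic polynomial time. We then show that the constant $6$ cannot be lowered: for every $\eps>0$, there are \emph{unweighted} graphs in which any spanner with additive stretch less than $6$ has $\Omega(n^{4/3+1/117-\eps})$ edges. In particular, $+4$ spanners with $n^{4/3+o(1)}$ edges do not always exist. For $+4W_{\max}$ spanners of weighted graphs, we prove the stronger lower bound $n^{11/8-o(1)}$. We also obtain $+2W$-subsetwise spanners with $O(n\sqrt{|S|})$ edges.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices and positive edge weights. A spanning subgraph $H$ is a \emph{$+c$ spanner} if $d_H(s,t)\le d_G(s,t)+c$ for all $s,t\in V$. In weighted graphs the error is measured in units of edge weight. A \emph{$+cW_{\max}$ spanner} allows error $c\cdot\max_{e}w(e)$. A \emph{$+cW$ spanner} allows only the local error $cW_{st}$, where $W_{st}$ is the largest edge weight on the shortest $s$-to-$t$ path.

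Every unweighted graph has a $+2$ spanner with $\tilde{O}(n^{3/2})$ edges~\cite{ACIM99}, a $+4$ spanner with $\tilde{O}(n^{7/5})$ edges~\cite{Che13}, and a $+6$ spanner with $O(n^{4/3})$ edges~\cite{BKMP10}, where $\tilde{O}$ suppresses polylogarithmic factors. Abboud and Bodwin~\cite{AB17} proved that no constant stretch brings the exponent below $4/3$. The exponent is therefore known for every even stretch except $+4$. There, the best lower bound has been $\Omega(n^{4/3})$, which follows from graphs of girth eight or from a construction of Woodruff~\cite{Woo06}. Whether $O(n^{4/3})$ edges suffice is a central question of the area~\cite[Section 8.4, Problem 1]{survey}. Recent progress on $+4$ spanners concerns construction time~\cite{Qi25} and the pairwise and sourcewise variants~\cite{CCTY26}.

For weighted graphs, Ahmed et al.~\cite{ABSKS20} gave a $+4W_{\max}$ spanner with $\tilde{O}(n^{7/5})$ edges and a $+8W_{\max}$ spanner with $O(n^{4/3})$ edges. They asked for a $+6W_{\max}$ spanner with $O(n^{4/3})$ edges; see also~\cite[Section 8.4, Problem 4]{survey}. Two incomparable results come close. Elkin, Gitlitz, and Neiman~\cite{EGN21} achieved stretch $+(6+\eps)W$ with $O(n^{4/3}/\eps)$ edges, and La and Le~\cite{LL24} achieved stretch $+6W$ with $\tilde{O}(n^{4/3})$ edges. The same two losses occur for \emph{subsetwise} spanners, which only approximate distances within a set $S\subseteq V$: the known bounds are $+(2+\eps)W$ with $O(n\sqrt{|S|}/\eps)$ edges~\cite{EGN21} and $+2W$ with $\tilde{O}(n\sqrt{|S|})$ edges~\cite{LL24}. Our first result has neither loss.

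\begin{theorem}\label{thm:upper}
Let $G$ be an undirected weighted graph with $n$ vertices. In deterministic polynomial time, we can construct:
\begin{enumerate}
\item a $+6W$ spanner of $G$ with $O(n^{4/3})$ edges;
\item for any $S\subseteq V$, a $+2W$-subsetwise spanner with $O(n\sqrt{|S|})$ edges.
\end{enumerate}
\end{theorem}

Our second result shows that the stretch in Item 1 is best possible. It answers the question on $+4$ spanners in the negative.

\begin{theorem}\label{thm:lower}
For every $\eps>0$ and all sufficiently large $n$:
\begin{enumerate}
\item there is an unweighted graph with $n$ vertices in which every $+c$ spanner with $c<6$ has at least $n^{4/3+1/117-\eps}$ edges;
\item there is a weighted graph with $n$ vertices in which every $+4W_{\max}$ spanner, and hence every $+4W$ spanner, has at least $n^{11/8-\eps}$ edges.
\end{enumerate}
\end{theorem}

Thus, \emph{all graphs have $+cW$ spanners with $O(n^{4/3})$ edges if and only if $c\ge 6$}. The same threshold holds for $+cW_{\max}$ spanners and for $+c$ spanners of unweighted graphs. Theorem~\ref{thm:lower} also separates $+4$ spanners from $+4$ emulators, which need not be subgraphs and for which $\tilde{O}(n^{4/3})$ edges suffice~\cite{DHZ00}.

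We do not determine the exact exponent for stretch $+4$, where the upper bound remains $7/5$. We also make no attempt to match the running times in~\cite{LL24}.

\subsection{Techniques}

\subsubsection{\texorpdfstring{$+6W$}{+6W} spanners}

Knudsen~\cite{Knu14} builds a $+6$ spanner by adding $d=n^{1/3}$ edges per vertex and then buying shortest paths for pairs whose stretch is too large. A path with $l$ new edges shortens the distances of $\Omega(d^2l)$ vertex pairs, and in an unweighted graph each pair is charged $O(1)$ times. With real weights, a pair may be improved many times by tiny amounts. The extra $\eps W$ in~\cite{EGN21} rules out tiny improvements. La and Le~\cite{LL24} instead sample vertices separately for each scale of $l$, which costs logarithmic factors.

We choose all paths at once, by an election. The vertex pairs are voters, and the shortest paths are candidates whose cost is their number of new edges. Jiang, Munagala, and Wang~\cite{JMW20} proved that there is always an \emph{approximately stable committee}: a cheap set of candidates such that the number of voters who prefer any other candidate is small relative to its cost. Their theorem uses only the voters' rankings, so the size of an improvement plays no role. By Knudsen's count, a path with too large a stretch would contradict stability.

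\subsubsection{Lower bounds}

We force a sparse spanner to lose $+2$ at each end of a path, so that it has to preserve the middle \emph{exactly}. The loss at the ends comes from bicliques attached by subdivided edges, as in~\cite{Woo06,AB17}. The middle consists of $k$ disjoint copies of a dense gadget with many unique shortest paths of length about $\ell$. Our gadgets are built on lattice graphs of the kind that Coppersmith and Elkin~\cite{CE06} used for distance preservers. We connect bicliques to copies using the Ruzsa--Szemer\'edi construction~\cite{RS78}, so that the two bicliques at the ends of a path have only one copy in common. Earlier uses of this construction and its relatives for distances include~\cite{AB17,Bod21}.

Up to lower-order factors, there are $n/k$ bicliques with $k^2$ edges each, and every pair of a source biclique and a sink biclique has its own path. A $+4$ spanner then needs about $\min\{nk,\ (n/k)^2\ell\}$ edges. For $k^3=n\ell$ this is $n^{4/3}\ell^{1/3}$, so any polynomial $\ell$ beats $n^{4/3}$.

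The main difficulty is to let many paths of a gadget share an endpoint without losing uniqueness. In weighted graphs, small perturbations of the weights achieve this. In unweighted graphs, we apply the Ruzsa--Szemer\'edi construction again inside the gadget, once for each distance scale.

\section{Preliminaries}

Graphs are simple, and $[N]=\{0,\dots,N-1\}$. For each connected pair $s,t$, fix a shortest path $\pi_{st}$ and let $W_{st}$ be its largest edge weight. Theorem~\ref{thm:upper} holds for every such choice.

In the \emph{$d$-light initialization} $H_0$ of $G$~\cite{ABSKS20}, each vertex $a$ selects its $d$ lightest edges, or all its edges if it has fewer. Let $L(a)$ be the set of other endpoints of these edges. An edge outside $H_0$ is \emph{missing}, and $\phi(\pi)$ is the number of missing edges of a path $\pi$. If $a$ is an endpoint of a missing edge $e$, then $|L(a)|=d$ and $w(a,v)\le w(e)$ for all $v\in L(a)$. Let $L(\pi)$ be the union of the sets $L(a)$ over all endpoints $a$ of missing edges of $\pi$.

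We need three lemmas. The first is due to Ahmed et al.~\cite{ABSKS20}; see also~\cite{EGN21}.

\begin{lemma}\label{lem:nbr}
Every shortest path $\pi$ satisfies $|L(\pi)|\ge d\,\phi(\pi)/6$.
\end{lemma}

The second is an algorithmic version of a special case of~\cite[Theorem 1]{JMW20}.

\begin{lemma}\label{lem:stable}
Let $\cP$ be a finite set of candidates with positive integer costs $\phi(\pi)$. Let $U$ be a finite set of voters, each with a strict ranking of $\cP$, and let $K>0$ be rational. In deterministic polynomial time, we can find $Q\subseteq\cP$ of total cost at most $8K$ such that, for each $\pi\in\cP$, at most $4|U|\phi(\pi)/K$ voters rank $\pi$ strictly above every member of $Q$.
\end{lemma}

The third restates the construction of Ruzsa and Szemer\'edi~\cite{RS78}.

\begin{lemma}\label{lem:rs}
For every $N$, there are a set $Z_N$ of size $N^{1+o(1)}$ and maps $f,g:[N]\times[N]\to Z_N$ such that
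\[
f(r',v')=f(r,v)\ \text{ and }\ g(r',v'')=g(r,v)\quad\Longrightarrow\quad r'=r\ \text{ and }\ v'=v''=v.
\]
\end{lemma}

All three lemmas are proved in the Appendix.

\section{\texorpdfstring{$+6W$}{+6W} spanners}\label{sec:six}

This section proves Item 1 of Theorem~\ref{thm:upper}. For a path $\pi$, we write $d_\pi$ for the distance in $H_0\cup\pi$.

\begin{algorithm}[h]
\caption{$+6W$ spanners}\label{alg:six}
\begin{algorithmic}[1]
\State $d\gets\lceil n^{1/3}\rceil$, \ $U\gets V\times V$, \ $K\gets 25n^2/d^2$
\State $H_0\gets$ the $d$-light initialization of $G$
\State $\cP\gets\{\pi_{st} : \phi(\pi_{st})\ge1\}$, where $\pi$ has cost $\phi(\pi)$
\State Each voter $(u,v)\in U$ ranks $\cP$, preferring smaller $d_\pi(u,v)$ and breaking ties arbitrarily
\State $Q\gets$ the set given by Lemma~\ref{lem:stable}
\State \textbf{return} $H=H_0\cup\bigcup_{\pi\in Q}\pi$
\end{algorithmic}
\end{algorithm}

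Say that $\pi$ \emph{helps} the voter $(u,v)$ if $d_\pi(u,v)<d_H(u,v)$. Since $d_H\le d_{\pi'}$ for all $\pi'\in Q$, such a voter ranks $\pi$ strictly above every member of $Q$. Hence
\begin{equation}\label{eq:help}
\text{each $\pi\in\cP$ helps at most $4|U|\phi(\pi)/K$ voters.}
\end{equation}

\begin{theorem}
Algorithm~\ref{alg:six} runs in polynomial time and returns a $+6W$ spanner with $O(n^{4/3})$ edges.
\end{theorem}

\begin{proof}
We begin with the stretch. Suppose that $d_H(s,t)>d_G(s,t)+6W_{st}$, and let $\pi=\pi_{st}$. Then $\pi$ has a missing edge, so $\pi\in\cP$. Let $s'$ and $t'$ be the first and last vertices of $\pi$ that lie on one of its missing edges. The parts of $\pi$ before $s'$ and after $t'$ are in $H_0$, so
\[
d_H(s',t')>d_G(s',t')+6W_{st}.
\]
Take any $u_1\in L(s')$, $u_2\in L(t')$ and $v\in L(\pi)$. The vertex $v$ has an edge in $H_0$, of weight at most $W_{st}$, to a vertex of $\pi$ between $s'$ and $t'$. The edges $(s',u_1)$ and $(t',u_2)$ are also in $H_0$ and have weight at most $W_{st}$. Therefore
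\[
d_\pi(u_1,v)+d_\pi(u_2,v)\le d_G(s',t')+4W_{st}<d_H(s',t')-2W_{st}\le d_H(u_1,v)+d_H(u_2,v).
\]
So $\pi$ helps $(u_1,v)$ or $(u_2,v)$. Since $u_1$ and $u_2$ were arbitrary, $\pi$ helps all of $L(s')\times\{v\}$ or all of $L(t')\times\{v\}$. By Lemma~\ref{lem:nbr}, it helps at least $d^2\phi(\pi)/6$ voters in total. But \eqref{eq:help} allows only $4d^2\phi(\pi)/25$, a contradiction.

The number of edges is at most $nd+8K=O(n^{4/3})$. There are at most $n^2$ voters and $n^2$ candidates, and the rankings come from shortest path computations, so the running time is polynomial.
\end{proof}

\section{\texorpdfstring{$+2W$}{+2W}-subsetwise spanners}

For Item 2 of Theorem~\ref{thm:upper}, assume $S\ne\emptyset$. Run Algorithm~\ref{alg:six} with $d=\lceil\sqrt{|S|}\rceil$, $U=S\times V$ and $K=25n|S|/d$.

\begin{theorem}
With these parameters, the output is a $+2W$-subsetwise spanner with $O(n\sqrt{|S|})$ edges.
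\end{theorem}

\begin{proof}
Suppose that $d_H(s,t)>d_G(s,t)+2W_{st}$ for some $s,t\in S$, and let $\pi=\pi_{st}\in\cP$. For every $v\in L(\pi)$,
\[
d_\pi(s,v)+d_\pi(t,v)\le d_G(s,t)+2W_{st}<d_H(s,v)+d_H(t,v),
\]
so $\pi$ helps $(s,v)$ or $(t,v)$. By Lemma~\ref{lem:nbr}, it helps at least $d\phi(\pi)/6$ voters, while \eqref{eq:help} allows only $4d\phi(\pi)/25$. This proves the stretch. The number of edges is at most $nd+8K=O(n\sqrt{|S|})$.
\end{proof}

\section{Lower bounds for stretch less than six}

We now prove Theorem~\ref{thm:lower}. Section~\ref{sec:comp} reduces it to the construction of gadgets. Section~\ref{sec:wt} gives the weighted gadget, which is the simpler one, and Section~\ref{sec:unwt} gives the unweighted gadget.

\subsection{From gadgets to lower bounds}\label{sec:comp}

In a \emph{layered} graph, every edge joins two consecutive layers. A step along an edge is \emph{forward} if it goes to the higher layer, and \emph{backward} otherwise. A \emph{forward path} takes only forward steps.

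A \emph{$(k,b,\ell)$-gadget} consists of a layered graph $\Gamma$ with $\ell+3$ layers, a real cost $\omega(e)$ for each edge, and a set $\Lambda$ of forward paths called \emph{routes}. The vertices of the first layer are \emph{sources}, and those of the last layer are \emph{sinks}. Each of these two layers is a copy of $[k]\times[b]$. We require:
\begin{itemize}
\item[(G1)] Each route joins a source $(v,\alpha)$ to a sink $(v,\beta)$ with the same first coordinate $v$.
\item[(G2)] Each route is the unique forward path of minimum cost between its endpoints.
\item[(G3)] No two routes share an \emph{inner} edge, that is, an edge not incident to a source or a sink.
\end{itemize}
Each route has $\ell$ inner edges. By (G1) and (G2), each source and each sink lies on at most $b$ routes. The gadget is \emph{unweighted} if all costs are zero.

\begin{lemma}\label{lem:comp}
Given a $(k,b,\ell)$-gadget, there is a bipartite graph $G$ with $W_{\max}=1$ and at most $k|V(\Gamma)|+bk^{2+o(1)}$ vertices in which every $+4$ spanner has at least
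\[
k\,|\Lambda|\cdot\min\{\ell,\ k/b\}
\]
edges. If the gadget is unweighted, so is $G$.
\end{lemma}

\begin{proof}
Let $f,g:[k]\times[k]\to Z_k$ be given by Lemma~\ref{lem:rs}. We build $G$ in three steps.
\begin{enumerate}
\item Take disjoint copies $\Gamma_r$ of $\Gamma$, for $r\in[k]$.
\item To each source and each sink of each copy, attach a new path with three edges, called a \emph{tail}. Its other end is called a \emph{port}.
\item Create a \emph{source cluster} and a \emph{sink cluster} for each element of $Z_k\times[b]$. The port of the source $(v,\alpha)$ of $\Gamma_r$ belongs to the source cluster $(f(r,v),\alpha)$. The port of the sink $(v,\beta)$ of $\Gamma_r$ belongs to the sink cluster $(g(r,v),\beta)$. Add $k$ new vertices, called \emph{terminals}, to each cluster, and join them to all ports of that cluster.
\end{enumerate}
The number of vertices is $k|V(\Gamma)|+6bk^2+2bk|Z_k|$. The graph is layered, and hence bipartite, with the source terminals in layer $0$ and the sink terminals in layer $D=\ell+10$.

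Edges of tails and clusters have weight $1$. A copy of an edge $e$ of $\Gamma$ has weight $1-\delta(\max_{e'}\omega(e')-\omega(e))$, where $\delta>0$ is so small that all weights exceed $1-1/(D+6)$. If the gadget is unweighted, all weights equal $1$. Forward paths with the same endpoints have equally many edges, so (G2) also holds with weight in place of cost.

Let $H$ be a $+4$ spanner of $G$. Call a port \emph{full} if $H$ contains all $k$ edges between it and the terminals of its cluster. Consider a route $\lambda$ in a copy $\Gamma_r$, going from $(v,\alpha)$ to $(v,\beta)$, and let $p$ and $p'$ be the ports of its endpoints. We claim that \emph{if neither $p$ nor $p'$ is full, then $H$ contains $\lambda$.}

Choose terminals $s$ and $t$ such that $(s,p)$ and $(p',t)$ are edges of $G$ but not of $H$. These two edges, the two tails and $\lambda$ form an $s$-to-$t$ path in $G$ of weight $w(\lambda)+8\le D$. So $H$ contains a simple $s$-to-$t$ path $\pi$ with
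\begin{equation}\label{eq:budget}
w(\pi)\le w(\lambda)+12\le D+4.
\end{equation}
If $\pi$ takes $j$ backward steps, it has $D+2j$ edges. For $j\ge3$ its weight would exceed $D+5$. Hence $j\le2$.

The interior vertices of a tail have degree two, so $\pi$ traverses each tail entirely or not at all. As $j\le2$, it never traverses a tail backward. Tails are the only connections among clusters and copies. Therefore $\pi$ consists of a path in the cluster of $s$, a tail, a path $\pi'$ in a single copy $\Gamma_{r'}$, another tail, and a path in the cluster of $t$. By Step 3, $\pi'$ goes from a source $(v',\alpha)$ to a sink $(v'',\beta)$, where
\[
f(r',v')=f(r,v)\qquad\text{and}\qquad g(r',v'')=g(r,v).
\]
Lemma~\ref{lem:rs} gives $r'=r$ and $v'=v''=v$. Thus $\pi'$ has the same endpoints as $\lambda$, and the two tails on $\pi$ are those of $p$ and $p'$.

Since $(s,p)\notin H$, the part of $\pi$ from $s$ to $p$ has at least three edges, all of weight $1$, and takes a backward step. The same holds for the part from $p'$ to $t$. This uses up both backward steps, so $\pi'$ is a forward path. Moreover, $w(\pi)\ge w(\pi')+12$, so \eqref{eq:budget} gives $w(\pi')\le w(\lambda)$. By (G2), $\pi'=\lambda$, which proves the claim.

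Finally, we count edges. The copies contain $k|\Lambda|$ routes in total. To a route contained in $H$, assign its $\ell$ inner edges. Any other route has a full port; assign to it a $1/b$ share of each of the $k$ terminal edges of that port. By (G3), and because each port serves at most $b$ routes, the shares of any edge of $H$ sum to at most one. Every route receives at least $\min\{\ell,k/b\}$, and the lemma follows.
\end{proof}

\subsection{\texorpdfstring{$+4W_{\max}$ spanners need $n^{11/8-o(1)}$ edges}{The weighted lower bound}}\label{sec:wt}

\begin{lemma}\label{lem:wt}
For every $\ell\ge1$, there is an $(\ell^3,\ell^2,\ell)$-gadget with $O(\ell^5)$ vertices and $\ell^7$ routes.
\end{lemma}

\begin{proof}
Let $k=\ell^3$ and $b=\ell^2$, so that $b^2=k\ell$. Besides the sources and sinks, the vertices are the pairs $(\tau,x)$ with $0\le\tau\le\ell$ and $x\in[2k\ell]$. For each $u\in[k]$, join $(\tau,x)$ to $(\tau+1,x+u)$ by an edge of cost $u^2$, whenever both vertices exist.

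For $v\in[k]$ and $\alpha,\beta\in[b]$, put $z=\alpha b+\beta$. Join the source $(v,\alpha)$ to $(0,z)$ with cost $2vz$, and join $(\ell,z+\ell v)$ to the sink $(v,\beta)$ with cost $-2vz$. These two edges and the path through $(\tau,z+\tau v)$, $0\le\tau\le\ell$, form a route. There are $kb^2=\ell^7$ routes and $O(\ell^5)$ vertices. Property (G1) is immediate, and (G3) holds because an inner edge of a route determines $v$ and then $z$.

For (G2), consider a forward path from the source $(v,\alpha)$ to the sink $(v,\beta)$. It goes from some $(0,z')$ to some $(\ell,z''+\ell v)$ by steps $u_1,\dots,u_\ell$, where $\lfloor z'/b\rfloor=\alpha$ and $z''\bmod b=\beta$. Since $z''-z'=\sum_i(u_i-v)$, its cost is
\[
\sum_i u_i^2-2v(z''-z')=\ell v^2+\sum_i(u_i-v)^2 .
\]
The route has cost $\ell v^2$. A path of no greater cost has $u_i=v$ for all $i$. Then $z'=z''=\alpha b+\beta$, so the path is the route.
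\end{proof}

\begin{proof}[Proof of Item 2 of Theorem~\ref{thm:lower}]
Lemmas~\ref{lem:comp} and~\ref{lem:wt} give a graph with at most $\ell^{8+o(1)}$ vertices in which every $+4W_{\max}$ spanner has at least $\ell^3\cdot\ell^7\cdot\ell=\ell^{11}$ edges. Take $\ell=n^{1/8-o(1)}$ and add isolated vertices to reach exactly $n$ vertices.
\end{proof}

\subsection{\texorpdfstring{$+4$ spanners need $n^{4/3+1/117-o(1)}$ edges}{The unweighted lower bound}}\label{sec:unwt}

Without costs, a route must be the \emph{only} forward path between its endpoints. We store the cost of a step in an extra coordinate. Among parallel routes, each is then described by a position $z$ and a level $\gamma$. A forward path can drift from one such route to another, but only by increasing the level, and a small increase permits only a small change of position.

We choose the sources and sinks so that this observation can be iterated. If two levels agree in their first $i$ digits, then so do the two positions. Lemma~\ref{lem:rs} then forces the levels to agree in one more digit.

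\begin{lemma}\label{lem:unwt}
Fix an integer $q\ge1$. Let $M\to\infty$ through the integers, and let $N=M^q$. There is an unweighted $(k,b,\ell)$-gadget with
\[
k=N^{80},\qquad b=M^{2+o(1)}N^{74},\qquad \ell=N^6,\qquad |\Lambda|=N^{228},\qquad |V(\Gamma)|\le M^{2+o(1)}N^{154}.
\]
\end{lemma}

\begin{proof}
Let $T=19q$, so that $M^T=N^{19}$, and let $C=2^{T+4}$. Both are constants. We identify $[k]$ with the set of vectors $[N^{16}]^5$, and write $\|\cdot\|$ for the Euclidean norm.

\paragraph{Inner edges.}
Besides the sources and sinks, the vertices are the triples $(\tau,x,h)$ with $0\le\tau\le\ell$, $x\in[CN^{22}]^5$ and $h\in[CN^{38}]$. For each $u\in[N^{16}]^5$, join $(\tau,x,h)$ to $(\tau+1,\,x+u,\,h+\|u\|^2)$, whenever both vertices exist.

\paragraph{Lines.}
A \emph{seed} is a tuple $\xi=(\gamma_1,\dots,\gamma_T,a_1,\dots,a_T,e,y)$ with
\[
\gamma_i\in[M^2],\qquad a_i\in[M]^2,\qquad e\in[N^3]^2,\qquad y\in[N^{22}]^3 .
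\]
There are $M^{4T}N^{72}=N^{148}$ seeds. Let $B_i=2N^3(2M)^{T-i}$ for $0\le i\le T$. The \emph{level} and the \emph{position} of $\xi$ are
\[
\gamma=\sum_{i=1}^T\gamma_iM^{2(T-i)}\in[N^{38}],\qquad\quad z=\Big(e+\sum_{i=1}^TB_ia_i,\ \ y\Big)\in\mathbb{Z}^5 .
\]
We have $B_T/2=N^3$ and $B_i/2=MB_{i+1}$. So, by downward induction on $i$, both coordinates of $e+\sum_{j>i}B_ja_j$ lie in $[0,B_i/2)$. The case $i=0$ shows that $z\in[2^TN^{22}]^5$. It also follows that any two seeds $\xi',\xi''$ satisfy
\begin{equation}\label{eq:sep}
\|z''-z'\|\le B_i/2\quad\Longrightarrow\quad a'_j=a''_j\ \text{ for all } j\le i.
\end{equation}
Indeed, if $j\le i$ is the first index with $a'_j\ne a''_j$, then $z'$ and $z''$ differ in some coordinate by more than $B_j-B_j/2\ge B_i/2$. In particular, the pair $(z,\gamma)$ determines the seed.

For $v\in[N^{16}]^5$ and a seed $\xi$, the \emph{line} $(v,\xi)$ is the forward path through the vertices
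\[
\big(\tau,\ \ z+\tau v,\ \ \gamma+2\langle z,v\rangle+\tau\|v\|^2\big),\qquad 0\le\tau\le\ell .
\]
These vertices exist: the coordinates of $z+\tau v$ are less than $(2^T+1)N^{22}$, and the last entry is less than $(6+10\cdot2^T)N^{38}$. An edge of a line determines $v$, then $z$, and then $\gamma$. So distinct lines are edge-disjoint.

\paragraph{Routes.}
Identify $[M]^2$ with $[M^2]$, and let $f,g:[M^2]\times[M^2]\to Z_{M^2}$ be given by Lemma~\ref{lem:rs}. The pair $(e,y)$ takes $N^{72}$ values; encode it bijectively as $(\rho_1,\rho_2)\in[N^{36}]^2$. Define
\begin{align*}
\alpha(\xi)&=\big(\gamma_1,\ f(a_1,\gamma_2),\ f(a_2,\gamma_3),\ \dots,\ f(a_{T-1},\gamma_T),\ a_T,\ \rho_1\big),\\
\beta(\xi)&=\big(\gamma_1,\ g(a_1,\gamma_2),\ g(a_2,\gamma_3),\ \dots,\ g(a_{T-1},\gamma_T),\ a_T,\ \rho_2\big).
\end{align*}
Both labels lie in a set of size $b=M^4|Z_{M^2}|^{T-1}N^{36}=M^{2+o(1)}N^{74}$, which we identify with $[b]$. For each line $(v,\xi)$, join its first vertex to the source $(v,\alpha(\xi))$ and its last vertex to the sink $(v,\beta(\xi))$. The resulting paths are the routes. Properties (G1) and (G3) hold, there are $kN^{148}=N^{228}$ routes, and
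\[
|V(\Gamma)|=O(N^{6+110+38})+2kb\le M^{2+o(1)}N^{154}.
\]

\paragraph{Uniqueness.}
It remains to prove (G2). Consider any forward path from the source $(v,\alpha(\xi))$ to the sink $(v,\beta(\xi))$. Its inner edges lead from the first vertex of a line $(v,\xi')$ to the last vertex of a line $(v,\xi'')$, where
\[
\alpha(\xi')=\alpha(\xi)\qquad\text{and}\qquad\beta(\xi'')=\beta(\xi).
\]
Let $u_1,\dots,u_\ell$ be the vectors of these edges. Comparing the two end vertices gives
\[
\sum_\tau u_\tau=z''-z'+\ell v,\qquad\quad \sum_\tau\|u_\tau\|^2=\gamma''-\gamma'+2\langle z''-z',v\rangle+\ell\|v\|^2 .
\]
Expanding the squares, we obtain
\begin{equation}\label{eq:level}
\sum_\tau\|u_\tau-v\|^2=\gamma''-\gamma'.
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:drift}
\|z''-z'\|\le\sum_\tau\|u_\tau-v\|\le N^3\sqrt{\gamma''-\gamma'} .
\end{equation}

We show by induction on $i=1,\dots,T$ that $\gamma'_j=\gamma''_j=\gamma_j$ for all $j\le i$, and that $a'_j=a_j$ for all $j<i$. The case $i=1$ follows from the first entries of the labels. Suppose the statement holds for some $i<T$. Then $\gamma''-\gamma'<M^{2(T-i)}$, so \eqref{eq:drift} gives $\|z''-z'\|<N^3M^{T-i}\le B_i/2$. By \eqref{eq:sep}, $a'_i=a''_i$. The equalities of the labels now give
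\[
f(a'_i,\gamma'_{i+1})=f(a_i,\gamma_{i+1})\qquad\text{and}\qquad g(a'_i,\gamma''_{i+1})=g(a_i,\gamma_{i+1}).
\]
By Lemma~\ref{lem:rs}, $a'_i=a_i$ and $\gamma'_{i+1}=\gamma''_{i+1}=\gamma_{i+1}$. This completes the induction.

For $i=T$ we get $\gamma'=\gamma''=\gamma$. By \eqref{eq:level}, every $u_\tau$ equals $v$. Hence the path follows the line $(v,\xi')$ and $z'=z''$, so $\xi'=\xi''$. The induction shows that $\xi'$ agrees with $\xi$ in $\gamma_1,\dots,\gamma_T$ and $a_1,\dots,a_{T-1}$. The label $\alpha$ gives agreement in $a_T$ and $\rho_1$, and the label $\beta$ gives agreement in $\rho_2$. Thus $\xi'=\xi$, and the path is the route of $(v,\xi)$.
\end{proof}

\begin{proof}[Proof of Item 1 of Theorem~\ref{thm:lower}]
Apply Lemma~\ref{lem:comp} to the gadget of Lemma~\ref{lem:unwt}. We obtain an unweighted bipartite graph $G$ with at most $M^{2+o(1)}N^{234}=M^{234q+2+o(1)}$ vertices. Every $+4$ spanner of $G$ has at least
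\[
N^{80}\cdot N^{228}\cdot N^6/M^{2+o(1)}=M^{314q-2-o(1)}
\]
edges. In a bipartite graph, all paths between two given vertices have lengths of the same parity. So every $+c$ spanner of $G$ with $c<6$ is a $+4$ spanner.

Take $M=n^{1/(234q+2)-o(1)}$ and add isolated vertices to reach exactly $n$ vertices. The lower bound becomes $n^{(314q-2)/(234q+2)-o(1)}$. As $q$ grows, the exponent tends to $157/117=4/3+1/117$, so a sufficiently large constant $q=q(\eps)$ proves the claim.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:nbr}]
Let $e_i=(a_i,b_i)$, $1\le i\le l$, be the missing edges, ordered and oriented along $\pi$. We may assume $l\ge1$. Define
\[
I=\{j: j=1\text{ or }w(e_j)\le w(e_{j-1})\},\qquad J=\{j: j=l\text{ or }w(e_j)\le w(e_{j+1})\}.
\]
For each $j<l$, we have $j\in J$ or $j+1\in I$, so $|I|+|J|\ge l+1$. Reversing $\pi$ exchanges the roles of $I$ and $J$, so assume $|I|\ge l/2$. If $j\in I$, $i\le j-3$ and $v\in L(a_i)\cap L(a_j)$, then
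\[
d_G(a_i,a_j)\ge w(e_i)+w(e_{j-2})+w(e_{j-1})>w(e_i)+w(e_j)\ge w(a_i,v)+w(v,a_j),
\]
which is impossible. So each vertex lies in at most three of the sets $L(a_j)$ with $j\in I$, and $|L(\pi)|\ge d|I|/3\ge dl/6$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
We follow the scheme of~\cite{JMW20}, a minimax argument followed by iterated rounding. A linear program and a greedy cover make it deterministic and efficient. Assume $\cP\ne\emptyset$ and start with $Q=\emptyset$. We first describe one round, given a nonempty set $U'\subseteq U$ and a budget $K'$.

Let $X=\{x\in\mathbb{R}_{\ge0}^{\cP}:\sum_\pi\phi(\pi)x_\pi=K'\}$. For $x\in X$, let $x(u,\pi)$ be the total mass of $x$ on the candidates that $u$ ranks at least as high as $\pi$. Define
\[
F_\pi(x)=\sum_{u\in U'}\max\{0,\,2-x(u,\pi)\},\qquad \Phi(x,y)=\sum_\pi y_\pi F_\pi(x).
\]
The contribution of one voter to $\Phi(y,y)$ is a right-endpoint Riemann sum of the non-increasing function $\max\{0,2-z\}$, whose integral over $z\ge0$ is $2$. So $\Phi(y,y)\le2|U'|$ for every $y\in X$. The function $\Phi$ is continuous, convex in $x$ and linear in $y$, and $X$ is compact and convex. By the minimax theorem, some $x\in X$ has $\Phi(x,y)\le2|U'|$ for all $y\in X$. Concentrating $y$ on a single candidate gives
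\begin{equation}\label{eq:lp}
F_\pi(x)\le 2|U'|\phi(\pi)/K'\qquad\text{for all }\pi\in\cP.
\end{equation}
With one auxiliary variable for each maximum, finding $x\in X$ that satisfies \eqref{eq:lp} is a linear program of polynomial size. Fix a solution $x$.

If $\sum_\pi x_\pi<1$, declare every voter in $U'$ \emph{served}. Otherwise, let $A_u$ be the shortest prefix of the ranking of $u$ with mass at least $1$. While the set $R\subseteq U'$ of unserved voters has size more than $|U'|/4$, choose a candidate $\pi$ that lies in $A_u$ for at least $|R|\phi(\pi)/K'$ voters $u\in R$. Add $\pi$ to $Q$ and declare these voters served. Such a candidate exists because
\[
\sum_\pi x_\pi\,|\{u\in R:\pi\in A_u\}|\ \ge\ |R|\ =\ \sum_\pi x_\pi\,|R|\phi(\pi)/K'.
\]
We pay at most $4K'/|U'|$ per newly served voter, so the round costs at most $4K'$.

In both cases, a served voter $u$ who ranks $\pi$ strictly above every member of $Q$ has $x(u,\pi)<1$, and so contributes more than $1$ to $F_\pi(x)$. By \eqref{eq:lp}, there are at most $2|U'|\phi(\pi)/K'$ such voters. This remains true when $Q$ grows.

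In round $i=0,1,\dots$, let $U'$ be the set of voters not yet served, and let $K'=K/2^i$. Then $|U'|\le|U|/4^i$, so all voters are served after $O(1+\log|U|)$ rounds. The total cost is at most $\sum_i4K/2^i=8K$. The number of voters who rank $\pi$ strictly above all of $Q$ is at most $\sum_i2|U|\phi(\pi)/(2^iK)=4|U|\phi(\pi)/K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rs}]
By Behrend's theorem~\cite{Beh46}, there are distinct positive integers $s_0,\dots,s_{N-1}\le N^{1+o(1)}$ such that $s_i+s_j=2s_h$ only if $i=j=h$. Let $f(r,v)=r+s_v$ and $g(r,v)=r+2s_v$, with values in $Z_N=[N+2\max_v s_v]$. If $r'+s_{v'}=r+s_v$ and $r'+2s_{v''}=r+2s_v$, then subtracting gives $s_v+s_{v'}=2s_{v''}$. Hence $v=v'=v''$, and then $r'=r$.
\end{proof}

\end{document}
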